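\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theoreme}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathscr F}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[A short proof of local smoothing]{A short proof of local smoothing for Fourier integral operators in $2+1$ dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the local smoothing theorem of Gao, Miao and Yang for Fourier integral operators with cinematic curvature in $2+1$ dimensions. The argument gives the sharp $L^4$ estimate, which is due to Guth, Wang and Zhang for the Euclidean wave equation and to Gao, Liu, Miao and Xi in general. It rests on Plancherel's theorem, parabolic rescaling, and the fact that a quadratic polynomial has at most two roots. No bilinear restriction, decoupling, wave envelope or Kakeya estimate is needed.
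\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation and background}
Let $Z$ and $Y$ be smooth paracompact manifolds of dimensions $3$ and $2$, and let $\mathscr C\subset (T^*Z\setminus0)\times(T^*Y\setminus0)$ be a homogeneous canonical relation. Suppose that the projections from $\mathscr C$ to $T^*Y\setminus 0$ and to $Z$ are submersions. The covectors that $\mathscr C$ places over a point $z\in Z$ then form an immersed conic surface in $T^*_zZ$. If each of these cones has a nonzero principal curvature at every point, $\mathscr C$ is said to satisfy the \emph{cinematic curvature condition} \cite{MSS}. The basic example comes from the wave equation on a Riemannian surface.

At a fixed time, a wave in two space dimensions may lose $\bar s_p=\frac12-\frac1p$ derivatives in $L^p$, $2\leqslant p<\infty$, and no more \cite{SSS}. Sogge \cite{So91} found that integration in time recovers part of this loss. Mockenhaupt, Seeger and Sogge \cite{MSS} proved such estimates under the cinematic curvature condition, with a gain of almost $1/8$ of a derivative in $L^4$. Sharp estimates for large $p$ began with Wolff \cite{Wo}. They were obtained for $p\geqslant6$ by Bourgain and Demeter \cite{BD} in the Euclidean case, and by Beltran, Hickman and Sogge \cite{BHS} in general. Below $p=6$, Gao, Miao and Yang proved the following result.

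\begin{theoreme}[\cite{GMY}]\label{thm:1}
Let $\F\in I^{\sigma-\frac14}(Z,Y;\mathscr C)$, where $\mathscr C$ satisfies the cinematic curvature condition, and let $2\leqslant p\leqslant6$. Then $\F$ is bounded from $L^p_{\rm comp}(Y)$ to $L^p_{\rm loc}(Z)$ whenever $\sigma<-\bar s_p+\e(p)$, where
\[
\e(p)=\begin{cases}\frac38-\frac3{4p},&2\leqslant p\leqslant\frac{10}3,\\[3pt]
\frac3{16}-\frac1{8p},&\frac{10}3\leqslant p\leqslant6.\end{cases}
\]
\end{theoreme}

Their proof follows the bilinear method of Tao and Vargas \cite{TV}. It relies on Lee's bilinear oscillatory integral theorem \cite{Lee}, the Kakeya maximal theorem of \cite{MSS}, and the $L^6$ theorem of \cite{BHS}, hence on decoupling. Later, Guth, Wang and Zhang \cite{GWZ} settled the Euclidean problem in the plane by means of their wave envelope estimate. Gao, Liu, Miao and Xi combined that estimate with a variable coefficient Kakeya-type lemma, a further induction on scales and the maximal theorem of \cite{MSS}, and reached the sharp range.

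\begin{theoreme}[\cite{GLMX}]\label{thm:2}
Let $\F$ be as in Theorem \ref{thm:1} and $2\leqslant p\leqslant\infty$. Then $\F$ is bounded from $L^p_{\rm comp}(Y)$ to $L^p_{\rm loc}(Z)$ whenever $\sigma<\min\{0,\frac2p-\frac12\}$.
\end{theoreme}

Theorem \ref{thm:2} contains Theorem \ref{thm:1}. Indeed, for $2\leqslant p\leqslant\frac{10}3$ we have $-\bar s_p+\e(p)=\frac1{4p}-\frac18\leqslant0$. For $\frac{10}3\leqslant p\leqslant6$ we have
\[
-\bar s_p+\e(p)=\frac7{8p}-\frac5{16}=\Bigl(\frac2p-\frac12\Bigr)-\frac98\Bigl(\frac1p-\frac16\Bigr)\leqslant\min\Bigl\{0,\frac2p-\frac12\Bigr\}.
\]

In this paper we prove Theorem \ref{thm:2}, and with it Theorem \ref{thm:1}, by an elementary argument. Beyond the standard local form of $\F$, we use only Plancherel's theorem, integration by parts, Schur's test and Riesz--Thorin interpolation.

The applications listed in \cite{GMY} follow as they do there. For instance, the solution operators of the wave equation are sums of operators of the above kind, of orders $0$ and $-1$ (see \cite{MSS}), so one recovers the following.

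\begin{corollary}
Let $u$ solve the wave equation on a closed Riemannian surface $M$ with Cauchy data $(f,h)$. For every $\delta>0$,
\[
\|u\|_{L^4(M\times[0,1])}\leqslant C_\delta\bigl(\|f\|_{L^4_\delta(M)}+\|h\|_{L^4_{\delta-1}(M)}\bigr).
\]
\end{corollary}

There has been further recent progress for constant coefficients. OpenAI \cite{OAI} has announced the Euclidean conjecture in all dimensions, by a method based on a quaternionic Monge--Amp\`ere equation; see \cite{Wa}. Cushman, Demeter and Wu have found the sharp logarithmic loss in the square function estimate for the cone in $\R^3$. We know their work only through the account in \cite{Te}, and so cannot compare methods.

\subsection{A one-step estimate and an overview of the proof}
Fix a large constant $K$. Consider a wave $u$ with data $f$ whose frequencies lie in a shell of relative thickness $1/K$, and split it into pieces $u_j$ of aperture $1/K$. When the phase is close to that of the flat cone, we show that on a region of unit size
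\begin{equation}\label{eq:idea}
\|u\|_4\leqslant C\Bigl(\sum_j\|u_j\|_4^4\Bigr)^{1/4}+C_K\|f\|_2 .
\end{equation}
Here $C$ does not depend on $K$, and neither constant depends on the frequency $\lambda$. Each $u_j$ rescales to a wave of the same kind at frequency $\lambda/K^2$. Iteration therefore gives the bound $C_K\,C^{\log\lambda/\log K}$ in $L^4$, which is $O(\lambda^\delta)$ once $K$ is large.

The reason for \eqref{eq:idea} is that the products $u_j\overline{u_k}$, \emph{including those with $j=k$}, are almost orthogonal up to an error $C_K\|f\|_2^2$. A chord $\zeta$ of the cone joining sector $k$ to sector $j$ determines $j-k$ up to $O(1)$. It also lies in the plane tangent to the cone along an intermediate direction, close to sector $(j+k)/2$. A nonzero vector lies in at most two tangent planes, so $\zeta$ leaves only $O(1)$ choices for $(j,k)$. Using this orthogonality once for $|u|^2$ and once for $\sum_j|u_j|^2$ gives \eqref{eq:idea}.

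The ingredients have a history, and the closest earlier argument is that of \cite{GWZ}.
\begin{itemize}
\item Orthogonality of products of two pieces goes back to Fefferman \cite{Fe} and C\'ordoba \cite{Co}.
\item Passing to a thin shell that is preserved by rescaling is a device of \cite{BD,PS}, and is also used in \cite{GWZ}.
\item Estimating $\sum_j|u_j|^2$ through the overlap of its Fourier supports away from the origin is the idea of the Kakeya-type lemma in \cite{GWZ}, which builds on \cite{GSW}.
\item Rescaling in curved coordinates is used in \cite{Lee,BHS,GMY,GLMX}.
\end{itemize}
The simplification comes from a single overlap statement, Lemma \ref{lem:A}, whose tolerance is proportional to the length of the chord. It treats all sizes of $\zeta$ at once, so the remainder is just an $L^2$ norm and no intermediate scales have to be recorded. It is also stable under a small perturbation of the phase, uniformly in $\lambda$, so variable coefficients need no separate argument.

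Section \ref{sec:2} contains the reductions and the rescaling. Section \ref{sec:3} deduces Theorem \ref{thm:2} from the precise form of \eqref{eq:idea}, which is proved in Section \ref{sec:4}.

\subsection*{Notations}
Throughout, $K\geqslant100$ is an integer, to be chosen in Section \ref{sec:3}. Constants denoted by $C$ or implicit in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on $\F$, but \emph{not} on $K$, the frequency or the sector. A subscript $K$ allows dependence on $K$.

We fix a smooth $\beta:\R\to[0,1]$, supported in $[-1,1]$, with $\sum_{j\in\Z}\beta(\cdot-j)^2=1$. We also fix $\beta_*\in C_c^\infty((0,\infty))$ equal to $1$ on $[\frac12,2]$.

By \emph{nonstationary phase} we mean the following consequence of integration by parts. Let $\chi$ have bounded derivatives and be supported in a ball of bounded radius. If $\Theta$ is real, and on the support of $\chi$ one has $|\nabla\Theta|\gtrsim\Lambda$ and $|\partial^\alpha\Theta|\lesssim_\alpha\Lambda$ for $|\alpha|\geqslant1$, then $|\int\chi e^{i\Theta}|\lesssim_N(1+\Lambda)^{-N}$ for all $N$.

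\section{Preliminaries and reductions}\label{sec:2}

We start from the usual local representation (\cite[Proposition 6.1.4]{SoBook}; see also \cite[\S1.2]{BHS}). Once cut off to compact subsets of $Z$ and $Y$, and up to an operator with smooth kernel, $\F$ is a finite sum of operators which in suitable coordinates read
\[
\F f(z)=\int_{\R^2}e^{i\phi(z,\eta)}b(z,\eta)\widehat f(\eta)\dif\eta,\qquad z\in\R^3 .
\]
Here $b$ is a symbol of order $\sigma$ supported in a small conic neighborhood of a point, which we may take to be $z=0$, $\eta=(0,1)$. The phase is real, smooth and homogeneous of degree one in $\eta$, and satisfies:
\begin{itemize}
\item[$\mathbf H_1$] the vectors $\partial_{\eta_1}\nabla_z\phi$ and $\partial_{\eta_2}\nabla_z\phi$ are linearly independent;
\item[$\mathbf H_2$] if $G\ne0$ is orthogonal to both, then $\sum_lG_l\,\partial^2_{\eta\eta}\partial_{z_l}\phi$ has rank one.
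\end{itemize}
It suffices to treat one such operator.

Write $\phi(z,\eta)=\eta_2\psi(z,\omega)$ with $\omega=\eta_1/\eta_2$. The vectors in $\mathbf H_1$ span the same plane as $\nabla_z\psi$ and $\nabla_z\partial_\omega\psi$. The matrix in $\mathbf H_2$ is a multiple of $\langle G,\nabla_z\partial_\omega^2\psi\rangle$. Hence $\det(\nabla_z\psi,\nabla_z\partial_\omega\psi,\nabla_z\partial^2_\omega\psi)\neq0$. Put
\[
J_c(z)=\bigl(\partial_\omega\psi,\ \psi,\ \tfrac12\partial_\omega^2\psi\bigr)(z,c).
\]
Apply the inverse function theorem to $(z,c)\mapsto(J_c(z),c)$. We get a ball $B$ about the origin and $0<\e_0<1$ such that, for $|c|\leqslant\e_0$, the map $J_c$ is a diffeomorphism of $B$ onto its image. After shrinking $B$ and $\e_0$, all derivatives of $\psi$, $J_c$ and $J_c^{-1}$ are bounded there, uniformly in $c$. By $\mathbf H_1$ we may also arrange that
\begin{equation}\label{eq:inj}
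|\nabla_z\phi(z,\eta)-\nabla_z\phi(z,\eta')|\approx|\eta-\eta'|\qquad\text{if }z\in B,\ |\eta_1|\leqslant\e_0\eta_2,\ |\eta'_1|\leqslant\e_0\eta'_2 .
\end{equation}
By a partition of unity, we may assume that $b$ vanishes unless $|\eta_1|\leqslant\e_0\eta_2/4$, and that $ab=b$ for some real $a\in C_c^\infty(B)$.

\subsection{Reduction to sectors}
Let $\lambda\geqslant1$. Call an interval $I=[c-s,c+s]$ \emph{admissible} if $|c|+2s\leqslant\e_0$. For such $I$ put $\beta_I(\eta)=\beta((\eta_1/\eta_2-c)/s)$ and
\begin{align*}
T_If(z)&=a(z)\int_{\eta_2>0} e^{i\phi(z,\eta)}\beta\bigl(K\log(\eta_2/\lambda)\bigr)\beta_I(\eta)\widehat f(\eta)\dif\eta,\\
\widehat{P_If}(\eta)&=\beta_*(\eta_2/\lambda)\beta_I(\eta)\widehat f(\eta).
\end{align*}
Suppressing the dependence on $\lambda$ and $K$, define
\[
A_p(s)=\sup\bigl\{\|T_I\|_{L^p(\R^2)\to L^p(\R^3)}:\ I\text{ admissible of length }2s\bigr\}.
\]

The symbol of $P_I$ is the fixed function $\beta_*(\xi_2)\beta(\xi_1/\xi_2)$ composed with a linear map. So $P_I$ is bounded on every $L^p$, with an absolute constant. If the intervals $I_j$ have bounded overlap, then
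\begin{equation}\label{eq:l4}
\sum_j\|P_{I_j}f\|_4^4\lesssim\|f\|_4^4,
\end{equation}
by interpolation between the bounds $L^2\to\ell^2L^2$ and $L^\infty\to\ell^\infty L^\infty$.

Let $\F_\lambda$ be the operator $\F$ with $b$ replaced by $b(z,\eta)\beta(K\log(\eta_2/\lambda))^2$.

\begin{lemma}\label{lem:sector}
If $0<s\leqslant\e_0/4$ and $1\leqslant p\leqslant\infty$, then $\|\F_\lambda\|_{L^p\to L^p}\lesssim_K\lambda^\sigma s^{-1}A_p(s)$.
\end{lemma}

\begin{proof}
The function $\lambda^{-\sigma}b(z,\lambda\eta)\beta(K\log\eta_2)$ is supported in a fixed compact set and has derivatives $O_K(1)$. It therefore equals $\int h(z,y)e^{iy\cdot\eta}\dif y$ with $|h(z,y)|\lesssim_K(1+|y|)^{-3}$. Let $I$ run over the $O(s^{-1})$ intervals of length $2s$ with centers in $s\Z\cap[-\e_0/2,\e_0/2]$. They are admissible, and $\sum_I\beta_I^2=1$ on the support of $b$. Thus
\[
\F_\lambda f(z)=\lambda^\sigma\sum_I\int h(z,y)\,T_IP_I\bigl[f(\cdot+y/\lambda)\bigr](z)\dif y,
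\]
and Minkowski's inequality finishes the proof.
\end{proof}

By \eqref{eq:inj} and nonstationary phase,
\[
\Bigl|\int a(z)^2e^{i(\phi(z,\eta)-\phi(z,\eta'))}\dif z\Bigr|\lesssim(1+|\eta-\eta'|)^{-3}.
\]
Expanding $\|T_If\|_2^2$ and using Schur's test, we obtain the classical bound
\begin{equation}\label{eq:L2}
A_2(s)\lesssim1 .
\end{equation}

\subsection{Normalization of the phase function}\label{sec:normal}
Fix an admissible $I=[c-s,c+s]$ with $\mu:=s^2\lambda\geqslant1$. Introduce variables $w=(x_1,x_2,t)=(x,t)$ and $\xi$ by
\[
J_c(z)=(sx_1,\,s^2x_2,\,t),\qquad \eta=L\xi:=(s^{-1}\xi_1+cs^{-2}\xi_2,\ s^{-2}\xi_2).
\]
Then $\eta_1/\eta_2=c+s\xi_1/\xi_2$ and $\eta_2/\lambda=\xi_2/\mu$. Taylor's formula for $\psi(z,\cdot)$ at $c$ gives
\[
\phi(z,\eta)=\Phi(w,\xi):=w\cdot\gamma(\xi)+\xi_2E(w,\xi_1/\xi_2),\qquad\gamma(\xi)=(\xi_1,\xi_2,\xi_1^2/\xi_2),
\]
where
\[
E(w,\omega)=\frac{s\,\omega^3}2\int_0^1(1-\rho)^2(\partial_\omega^3\psi)\bigl(z(w),c+\rho s\omega\bigr)\dif\rho .
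\]
All derivatives of $w\mapsto z(w)$ are $O(1)$. Hence $\tilde a(w):=a(z(w))$, extended by zero, is smooth with derivatives $O(1)$. On its support, $|t|\lesssim1$ and
\begin{equation}\label{eq:E}
|\partial_w^\alpha\partial_\omega^lE(w,\omega)|\lesssim_{\alpha,l}s\qquad(|\omega|\leqslant1).
\end{equation}

With $g(y)=f(L^{-\mathsf T}y)$ we have $T_If(z)=Sg(w)$, where
\[
Sg(w)=\tilde a(w)\int e^{i\Phi(w,\xi)}m(\xi)\widehat g(\xi)\dif\xi,\qquad m(\xi)=\beta\bigl(K\log(\xi_2/\mu)\bigr)\beta(\xi_1/\xi_2).
\]
The Jacobian of $w\mapsto z$ is $\approx s^3$ and $\det L=s^{-3}$. So the two changes of variables scale $L^p$ norms by comparable factors, and
\begin{equation}\label{eq:TS}
\|T_I\|_{L^p\to L^p}\approx\|S\|_{L^p\to L^p}.
\end{equation}

For integers $|j|\leqslant K$, let $S_j$ be the operator $S$ with $m$ replaced by
\[
m_j(\xi)=m(\xi)\,\beta(K\xi_1/\xi_2-j)^2 .
\]
Then $S=\sum_jS_j$. The interval $I_j$ with center $c+js/K$ and length $2s/K$ is admissible, and comparing symbols shows that $S_jg(w)=T_{I_j}P_{I_j}P_If(z)$. By \eqref{eq:l4} and the same changes of variables,
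\begin{equation}\label{eq:children}
\sum_j\|S_jg\|_4^4\lesssim A_4(s/K)^4\,\|g\|_4^4 .
\end{equation}

\begin{lemma}\label{lem:kernel}
There is a constant $R\geqslant1$, depending only on $\F$, such that the kernel $\kappa(w,y)$ of $S$ vanishes for $|t|>R$ and satisfies
\[
|\kappa(w,y)|\lesssim_K|x-y|^{-3}\qquad\text{if }|x-y|\geqslant R.
\]
Moreover, if $\lambda^{-1/2}\leqslant\e_0/4$, then
\begin{equation}\label{eq:base}
A_p(\lambda^{-1/2})\lesssim_K1\qquad(1\leqslant p\leqslant\infty).
\end{equation}
\end{lemma}

\begin{proof}
With $\varphi(w,\xi)=t\xi_1^2/\xi_2+\xi_2E(w,\xi_1/\xi_2)$,
\[
\kappa(w,y)=\tilde a(w)\,\mu^2\int e^{i\mu[(x-y)\cdot\xi+\varphi(w,\xi)]}m(\mu\xi)\dif\xi .
\]
The function $m(\mu\xi)$ does not depend on $\mu$. It is supported where $|\xi_1|\leqslant\xi_2$ and $\frac12\leqslant\xi_2\leqslant2$, and there the $\xi$-derivatives of $\varphi$ are $O(1)$ for $w\in\operatorname{supp}\tilde a$. Take $R$ larger than $|t|$ and $2|\nabla_\xi\varphi|$ on this set. For $|x-y|\geqslant R$, nonstationary phase gives $|\kappa|\lesssim_K\mu^2(\mu|x-y|)^{-3}\leqslant|x-y|^{-3}$.

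If $s=\lambda^{-1/2}$, then $\mu=1$ and $\kappa$ is also bounded. Schur's test and \eqref{eq:TS} give \eqref{eq:base}.
\end{proof}

\section{Reduction to a local estimate}\label{sec:3}

We keep the notation of Section \ref{sec:normal}. For $n\in\Z^2$ put $\chi_n(w)=\beta(x_1-n_1)\beta(x_2-n_2)$, so that $\sum_n\chi_n^2=1$. Here is the precise form of \eqref{eq:idea}.

\begin{proposition}\label{prop:local}
There is $s_0=s_0(K)\in(0,\e_0/4]$ such that, if $\lambda^{-1/2}\leqslant s\leqslant s_0$, then for all $n\in\Z^2$ and $g\in L^2(\R^2)$,
\[
\int\chi_n^2\,|Sg|^4\leqslant C\sum_j\|S_jg\|_4^4+C_K\|g\|_2^4 .
\]
\end{proposition}

We prove it in the next section, and first draw the conclusion.

\begin{proof}[Proof of Theorem \ref{thm:2}]
\emph{Step 1. Localization.} We claim that there is $C_0\geqslant2$, independent of $K$, such that
\begin{equation}\label{eq:rec}
A_4(s)\leqslant C_0A_4(s/K)+C_K\qquad(\lambda^{-1/2}\leqslant s\leqslant s_0).
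\end{equation}
Given $g\in L^4(\R^2)$, let $g_n$ be its restriction to the disc $|y-n|\leqslant R+2$. By Lemma \ref{lem:kernel}, on the support of $\chi_n$ we have
\[
|S(g-g_n)(w)|\lesssim_KH(w):=\mathbf 1_{\{|t|\leqslant R\}}\int(1+|x-y|)^{-3}|g(y)|\dif y .
\]
Young's inequality gives $\|H\|_4\lesssim\|g\|_4$. Hence
\[
\|Sg\|_4^4=\sum_n\int\chi_n^2|Sg|^4\leqslant8\sum_n\int\chi_n^2|Sg_n|^4+C_K\|g\|_4^4 .
\]
By Proposition \ref{prop:local}, \eqref{eq:children} and the bound $\|g_n\|_2\lesssim\|g_n\|_4$,
\[
\int\chi_n^2|Sg_n|^4\leqslant\bigl(CA_4(s/K)^4+C_K\bigr)\|g_n\|_4^4 .
\]
Since $R$ does not depend on $K$, we have $\sum_n\|g_n\|_4^4\lesssim\|g\|_4^4$. Now \eqref{eq:rec} follows from \eqref{eq:TS}.

\smallskip
\emph{Step 2. Iteration.} Given $\delta>0$, fix $K\geqslant C_0^{1/\delta}$. Let $\lambda\geqslant s_0^{-2}$, and let $l\geqslant0$ be the largest integer with $s:=K^l\lambda^{-1/2}\leqslant s_0$. Applying \eqref{eq:rec} $l$ times and then \eqref{eq:base}, we get
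\[
A_4(s)\lesssim_KC_0^{\,l}\leqslant K^{l\delta}\leqslant\lambda^\delta .
\]
Note that $s>s_0/K$. Use Lemma \ref{lem:sector} with this $s$ for $p=2,4$, and with $\lambda^{-1/2}$ in place of $s$ for $p=\infty$. Together with \eqref{eq:L2} and \eqref{eq:base}, it gives
\[
\|\F_\lambda\|_{L^2\to L^2}\lesssim_K\lambda^\sigma,\qquad\|\F_\lambda\|_{L^4\to L^4}\lesssim_K\lambda^{\sigma+\delta},\qquad\|\F_\lambda\|_{L^\infty\to L^\infty}\lesssim_K\lambda^{\sigma+\frac12}.
\]
By interpolation,
\[
\|\F_\lambda\|_{L^p\to L^p}\lesssim_K\lambda^{\sigma+\delta-\min\{0,\frac2p-\frac12\}}\qquad(2\leqslant p\leqslant\infty).
\]
Under the hypothesis of the theorem, the exponent is negative for small $\delta$. These bounds can then be summed over all $\lambda\in e^{\Z/K}$ with $\lambda\geqslant s_0^{-2}$. The sum of the corresponding $\F_\lambda$ differs from $\F$ by an operator with bounded frequency support. That operator has a bounded kernel, so it maps $L^p_{\rm comp}$ to $L^p_{\rm loc}$.
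\end{proof}

\section{Orthogonality of the products}\label{sec:4}

It remains to prove Proposition \ref{prop:local}. Fix $n$ and $g$, and put
\[
F_{jk}=\chi_n\,S_jg\,\overline{S_kg}\qquad(|j|,|k|\leqslant K).
\]
The symbol $m_j$ is supported in
\[
\Sigma_j=\bigl\{\xi:\ |\log(\xi_2/\mu)|\leqslant1/K,\ \ |\xi_1/\xi_2|\leqslant1,\ \ |\xi_1/\xi_2-j/K|\leqslant1/K\bigr\}.
\]
Let $D_{jk}$ be the open set of all $\zeta\in\R^3$ such that
\begin{equation}\label{eq:D}
\bigl|\zeta-\bigl(\gamma(\xi)-\gamma(\xi')\bigr)\bigr|<K^{-3}|\xi-\xi'|\qquad\text{for some }\xi\in\Sigma_j,\ \xi'\in\Sigma_k .
\end{equation}
We need two facts about these sets.

\begin{lemma}\label{lem:A}
Each $\zeta\in\R^3$ belongs to $D_{jk}$ for at most $C$ pairs $(j,k)$, where $C$ is an absolute constant.
\end{lemma}

\begin{lemma}\label{lem:B}
If $s_0(K)$ is small enough and $s\leqslant s_0$, then $\|\widehat{F_{jk}}\|_{L^2(\R^3\setminus D_{jk})}\lesssim_K\|g\|_2^2$.
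\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Split each $\widehat{F_{jk}}$ into its parts inside and outside $D_{jk}$. Apply Cauchy--Schwarz and Lemma \ref{lem:A} to the former, and the triangle inequality and Lemma \ref{lem:B} to the latter. By Plancherel's theorem, for any set $\mathcal P$ of pairs,
\begin{equation}\label{eq:orth}
\Bigl\|\sum_{(j,k)\in\mathcal P}F_{jk}\Bigr\|_2^2\leqslant C\sum_{(j,k)\in\mathcal P}\|F_{jk}\|_2^2+C_K\|g\|_2^4 .
\end{equation}
Since $|F_{jk}|^2=F_{jj}F_{kk}$, we have $\sum_{j,k}\|F_{jk}\|_2^2=\|\sum_jF_{jj}\|_2^2$. Use \eqref{eq:orth} first for the set of all pairs and then for the diagonal:
\begin{align*}
\int\chi_n^2|Sg|^4=\Bigl\|\sum_{j,k}F_{jk}\Bigr\|_2^2&\leqslant C\Bigl\|\sum_jF_{jj}\Bigr\|_2^2+C_K\|g\|_2^4\\
&\leqslant C\sum_j\|F_{jj}\|_2^2+C_K\|g\|_2^4 .
\end{align*}
Finally, $\|F_{jj}\|_2^2\leqslant\|S_jg\|_4^4$.
\end{proof}

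\subsection{Proof of Lemma \ref{lem:A}}
Let $\zeta\in D_{jk}$, and take $\xi=r(u,1)$ and $\xi'=r'(u',1)$ as in \eqref{eq:D}. Then $|u|,|u'|\leqslant1$ and
\[
r,r'=\mu\bigl(1+O(1/K)\bigr),\qquad u=j/K+O(1/K),\qquad u'=k/K+O(1/K).
\]
Put
\[
\zeta^0=\gamma(\xi)-\gamma(\xi')=r(u,1,u^2)-r'(u',1,u'^2).
\]
We have $|\xi-\xi'|\leqslant|\zeta^0|\lesssim\mu$. So \eqref{eq:D} implies that $\zeta\neq0$ and
\begin{equation}\label{eq:close}
|\zeta-\zeta^0|\leqslant2K^{-3}|\zeta|\lesssim K^{-3}\mu .
\end{equation}
In particular $\zeta_1=\mu(j-k)/K+O(\mu/K)$. Thus $\zeta$ leaves $O(1)$ choices for $j-k$.

To locate $j+k$, consider the polynomial $q_\zeta(v)=\zeta_2v^2-2\zeta_1v+\zeta_3$. It is linear in $\zeta$, and $|q_\zeta(v)|\leqslant3|\zeta|$ for $|v|\leqslant1$. The polynomial
\[
q_{\zeta^0}(v)=r(v-u)^2-r'(v-u')^2
\]
vanishes at the point
\[
v_*=\frac{\sqrt r\,u+\sqrt{r'}\,u'}{\sqrt r+\sqrt{r'}}=\frac{j+k}{2K}+O(1/K).
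\]
By \eqref{eq:close}, $v_*$ therefore lies in the set
\[
V=\bigl\{v\in[-1,1]:\ |q_\zeta(v)|\leqslant6K^{-3}|\zeta|\bigr\},
\]
which depends only on $\zeta$.

Suppose that $V$ contained three points at mutual distances at least $1/K$. Lagrange interpolation at these points would bound each $|\zeta_i|$ by $3K^2\cdot6K^{-3}|\zeta|=18|\zeta|/K$. This is impossible, because $\zeta\ne0$ and $K\geqslant100$. So $V$ is covered by two intervals of length $2/K$, and $\zeta$ leaves $O(1)$ choices for $j+k$. \qed

\subsection{Proof of Lemma \ref{lem:B}}
We have
\[
\widehat{F_{jk}}(\zeta)=\iint\mathcal I(\zeta,\xi,\xi')\,(m_j\widehat g)(\xi)\,\overline{(m_k\widehat g)(\xi')}\dif\xi\dif\xi',\qquad\mathcal I=\int\chi_n\tilde a^2e^{i\Theta}\dif w .
\]
Here, with $\zeta^0=\gamma(\xi)-\gamma(\xi')$ as before,
\[
\Theta(w)=w\cdot(\zeta^0-\zeta)+\mathcal E(w),\qquad\mathcal E(w)=\xi_2E(w,\xi_1/\xi_2)-\xi_2'E(w,\xi_1'/\xi_2').
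\]
The amplitude $\chi_n\tilde a^2$ has derivatives $O(1)$ and is supported in a ball of radius $O(1)$.

The $\xi$-gradient of $\xi_2E(w,\xi_1/\xi_2)$ is $(\partial_\omega E,\,E-\omega\partial_\omega E)$. By \eqref{eq:E} and the mean value theorem in the convex sector $|\xi_1|\leqslant\xi_2$,
\[
|\partial_w^\alpha\mathcal E|\lesssim_\alpha s|\xi-\xi'| .
\]
In the same way, $|\zeta^0|\lesssim|\xi-\xi'|$.

Let $\zeta\notin D_{jk}$, $\xi\in\Sigma_j$ and $\xi'\in\Sigma_k$, and put $\Lambda=|\zeta-\zeta^0|$. Then $|\xi-\xi'|\leqslant K^3\Lambda$, and hence also $|\zeta|\lesssim K^3\Lambda$. Choose $s_0$ to be a sufficiently small constant multiple of $K^{-3}$. Then $|\nabla\Theta|\geqslant\Lambda/2$ and $|\partial^\alpha\Theta|\lesssim_\alpha\Lambda$ for $|\alpha|\geqslant1$. Nonstationary phase yields
\[
|\mathcal I|\lesssim(1+\Lambda)^{-5}\lesssim_K(1+|\zeta|)^{-2}(1+|\xi-\xi'|)^{-3}.
\]
By Schur's test, $|\widehat{F_{jk}}(\zeta)|\lesssim_K(1+|\zeta|)^{-2}\|g\|_2^2$ for $\zeta\notin D_{jk}$. The function $(1+|\zeta|)^{-2}$ belongs to $L^2(\R^3)$, so the lemma follows. \qed

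\section{Comments on higher dimensional cases}

The argument is tied to two space dimensions in two ways. First, it applies Plancherel's theorem to $|u|^2$, and the critical Euclidean exponent $2n/(n-1)$ equals $4$ only when $n=2$. Second, a spacelike vector in $\R^{n+1}$ lies in an $(n-2)$-dimensional family of hyperplanes tangent to the light cone. The overlap in Lemma \ref{lem:A} therefore grows with $K$ when $n\geqslant3$.

Some obstruction is to be expected for an argument that uses only cinematic curvature. In odd dimensions $n\geqslant3$, the gain of almost $1/p$ derivatives can fail under that condition when $p<2(n+1)/(n-1)$; see \cite{BHS}.

\end{document}
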